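\documentclass[12pt]{article}
\usepackage{amsthm,amsmath,amssymb}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks,citecolor=blue,urlcolor=blue]{hyperref}
\allowdisplaybreaks
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\XX}{\mathbb{X}}
\newcommand{\ud}{\mathrm{d}}
\newcommand{\db}{\bar{\mathrm{d}}}
\newcommand{\ep}{\varepsilon}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\sA}{\mathsf{A}}
\newcommand{\one}{\mathbf{1}}

\begin{document}

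\title{Exact moment growth for space-time fractional diffusions in the critical dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine the growth of the high moments for the equation $\left(\partial^\beta+\frac\nu2(-\Delta)^{\alpha/2}\right)u=\lambda u\dot W$, with space-time white noise and $\beta\le1$, on the boundary $d/\alpha+1/\beta=2$ of Dalang's condition. The noise is mollified and $\lambda$ is tuned to the critical window. When the mollification is removed, the $p$-th moment of a local average of $u$ is $\exp(e^{(c_*+o(1))p})$, where $c_*$ is given by a sharp Sobolev constant. For $\beta=2/3$ on the line, $c_*=3\sqrt3\pi/4$. For the critical two-dimensional stochastic heat flow, $c_*=8\pi/\|Q\|_{L^2}^2$, where $Q$ is the Townes soliton, and the upper tail is $y^{-(1/c_*+o(1))\log\log y}$. We also prove that the binding energy of $N$ planar bosons with point interaction is $(8.567\ldots+o(1))^N$, the rate predicted by Hammer and Son.
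\end{abstract}

\section{Introduction}

The subject of this article is the stochastic partial differential equation
\begin{equation}\label{E:SPDE}
\begin{cases}
\displaystyle\left(\partial^\beta+\frac\nu2(-\Delta)^{\alpha/2}\right)u(t,x)=\lambda u(t,x)\dot W(t,x),& t>0,\ x\in\R^d,\\[0.5em]
u(0,x)=u_0(x),& x\in\R^d,
\end{cases}
\end{equation}
where $\beta\in(1/2,1]$, $\alpha\in(0,2]$, $\nu>0$, and $\dot W$ is a space-time white noise. Here $\partial^1=\partial/\partial t$, and for $\beta<1$,
\[
\partial^\beta f(t)=\frac1{\Gamma(1-\beta)}\int_0^t\frac{f'(s)}{(t-s)^\beta}\,\ud s
\]
is the {\it Caputo derivative}. The function $u_0$ is continuous, with $0<\inf u_0\le\sup u_0<\infty$. We ask how fast the moments of $u$ grow in the {\it critical dimension}
\begin{equation}\label{E:Crit}
\frac d\alpha+\frac1\beta=2 .
\end{equation}
In our range of parameters, \eqref{E:Crit} consists of the two cases
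\begin{equation}\label{E:Cases}
\left\{\begin{alignedat}{3}
&d=1,\quad&&\beta\in[2/3,1],\quad&&\alpha=\beta/(2\beta-1),\\
&d=2,\quad&&\beta=1,\quad&&\alpha=2.
\end{alignedat}\right.
\end{equation}
We first recall what is known.

When $d/\alpha+1/\beta<2$, which is {\it Dalang's condition} for \eqref{E:SPDE}, Chen, Hu, Hu and Huang \cite{CHHH} constructed a random field solution. They also bounded the moments from above for Riesz kernel noises, and conjectured that their bound is sharp \cite[Remark 3.12]{CHHH}. For white noise the bound takes the form
\begin{equation}\label{E:Sub}
\EE|u(t,x)|^p\le C^p\exp\left(Ct\,p^{\,1+1/(2\beta-1-\beta d/\alpha)}\right).
\end{equation}
Matching lower bounds were proved by Hu and Wang \cite{HW} for colored noises and by Chen, Guo and Song \cite{CGS} for white noise. Exact constants have been found for time-independent noise \cite{CE} and for the wave equation on the line with fractional noise \cite{BCW}. The exponent of $p$ in \eqref{E:Sub} blows up as the parameters approach \eqref{E:Crit}.

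When \eqref{E:Crit} holds, the noise has to be mollified and $\lambda$ has to tend to zero in a narrow window. For $d=2$, Bertini and Cancrini \cite{BC} found this window, and Gu, Quastel and Tsai \cite{GQT} proved that all moments converge in it. The limit of $u$ is the {\it critical stochastic heat flow} of Caravenna, Sun and Zygouras \cite{CSZ}; see Tsai \cite{Tsai} for the mollified equation. Its $N$-th moment is governed by the Hamiltonian of $N$ planar bosons with point interaction \cite{DFT,DR}. The estimates in these works give the upper bound $\exp(e^{CN^2})$. Rajeev \cite{Raj} predicted that the binding energy of the bosons is exponential in $N$, which suggests the order $\exp(e^{CN})$. Hammer and Son \cite{HS} predicted that, for large $N$, each added boson multiplies the binding energy by $8.567\ldots$; see \cite{BP} for numerical evidence. Ganguly and Nam \cite{GN} proved the lower bound $\exp(e^{cN})$ for some $c>0$, together with estimates of the upper tail. Near-optimal bounds for the flow and for the Bose gas were recently obtained by Li and Wang \cite{LW}. To our knowledge, the exact rate had not been established in any of the cases \eqref{E:Cases}.

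We prove that in all these cases the $p$-th moment is $\exp(e^{(c_*+o(1))p})$, and we compute $c_*$. For the stochastic heat flow, $e^{c_*}$ is the constant of Hammer and Son. We also find the exact logarithmic asymptotics of its upper tail.

The proof has three ingredients. First, the Fourier transform of the fundamental solution is completely monotone in time. We use this to remove the memory of the equation, in the spirit of \cite{CC}, and to write the $N$-th moment in terms of $N$ bosons that carry a momentum and an energy. Second, as in \cite{DFT,Raj,DR,GQT}, we sum the repeated collisions of a single pair. What remains is a geometric series in an {\it exchange operator} $\sA$. The third ingredient is the main one: we compute the norm of $\sA$ to leading order in $N$. For this we split the collisions according to the share of the total energy that the colliding pair carries. Pairs with a small share obey a mean-field inequality with the sharp Sobolev constant, and all other pairs contribute $O(N^{9/10})$. The splitting is scale invariant, so it treats all scales at once. Mean-field theory with a scale dependent coupling is the heuristic of \cite{HS}. For attractive bosons with a regular potential, rigorous mean-field results can be found in \cite{LNR}.

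The paper is arranged in the following way. Section \ref{Sec:Pre} describes the mollified equation and the critical window, and Section \ref{Sec:Main} states the results. Section \ref{Sec:Mom} derives the moment formulas, and Section \ref{Sec:A} bounds the exchange operator. The three theorems are proved in Sections \ref{Sec:Moments}, \ref{Sec:Tail} and \ref{Sec:Bose}. Appendix \ref{Sec:App} contains the facts that we use about the Mittag-Leffler function and the evaluation of the constants.

\section{Preliminary}\label{Sec:Pre}

From now on $(\alpha,\beta,d)$ is as in \eqref{E:Cases}. We write
\[
\hat v(k)=\int_{\R^d}e^{-ik\cdot x}v(x)\,\ud x,\qquad \db k=(2\pi)^{-d}\ud k,\qquad a(k)=\frac\nu2|k|^\alpha .
\]
For a random variable, $\|\cdot\|_p$ is the $L^p(\Omega)$ norm. The letters $c$ and $C$ denote positive constants that may change from line to line. They never depend on the order $N$ of the moment or on the mollification scale $\ep$.

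Let $Z$ and $Y$ be the two fundamental solutions of \cite[Theorem 3.1]{CHHH}. Both are nonnegative, $Z(t,\cdot)$ is a probability density, and
\begin{equation}\label{E:FY}
\hat Y(t,k)=t^{\beta-1}E_{\beta,\beta}\big(-t^\beta a(k)\big)>0,
\end{equation}
where $E_{\beta,\beta}$ is the {\it Mittag-Leffler function}. Hence $J_0(t,\cdot):=Z(t,\cdot)*u_0$ lies between two positive constants. The function $Y(1,\cdot)$ is even and continuous, $Y(1,0)>0$, and
\begin{equation}\label{E:Y}
Y(t,x)=t^{-\beta}Y(1,t^{-\beta/\alpha}x),\qquad 0\le Y(1,x)\le C(1+|x|)^{-d-\alpha};
\end{equation}
see Appendix \ref{Sec:App}. By \eqref{E:Crit},
\begin{equation}\label{E:Theta}
\|Y(t,\cdot)\|_{L^2}^2=\frac\Theta t,\qquad\text{where}\quad\Theta:=\int_{\R^d}E_{\beta,\beta}^2(-a(k))\,\db k .
\end{equation}

Let $\Lambda$ be a continuous, nonnegative and nonnegative definite function on $\R^d$ with $\int\Lambda(x)\ud x=1$ and $\int|x|^2\Lambda(x)\ud x<\infty$. Put $\Lambda_\ep(x)=\ep^{-d}\Lambda(x/\ep)$, and let $\dot W_\ep$ be the centered Gaussian noise with covariance $\delta_0(t-s)\Lambda_\ep(x-y)$.

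\begin{definition}\label{D:Window}
Let $\gamma>0$. The couplings $\lambda_\ep>0$ are in the {\it critical window with parameter $\gamma$} if
\begin{equation}\label{E:Window}
\lambda_\ep^{-2}=\int_0^\infty e^{-\gamma t}\,\|Y(t,\cdot)*\Lambda_\ep\|_{L^2}^2\,\ud t+o(1)\qquad\text{as }\ep\to0 .
\end{equation}
The {\it mollified solution} $u_\ep$ is the solution of the It\^o equation
\[
u_\ep(t,x)=J_0(t,x)+\lambda_\ep\int_0^t\int_{\R^d}Y(t-s,x-y)u_\ep(s,y)W_\ep(\ud s,\ud y).
\]
\end{definition}

The solution exists and is unique by \cite[Theorem 3.5]{CHHH}. The right side of \eqref{E:Window} is of order $\log(1/\ep)$. When $d=2$ and $\nu=1$, \eqref{E:Window} is the window of \cite{GQT,Tsai}, and $\log\gamma$ is the parameter $\theta$ of \cite{Tsai}. Indeed, the integral equals $(2\pi)^{-1}\iint K_0(\ep\sqrt\gamma\,|x-y|)\Lambda(x)\Lambda(y)\ud x\ud y$, and one expands the Bessel function $K_0$ at zero.

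We shall use the following {\it scaling property}, which is a change of variables. For $r>0$, the field
\begin{equation}\label{E:Scaling}
\tilde u(t,x)=u_\ep(rt,r^{\beta/\alpha}x)
\end{equation}
is again a mollified solution. It has the same coupling, the mollification scale $r^{-\beta/\alpha}\ep$, and the window parameter $r\gamma$.

Finally, we fix a nonzero test measure $\phi$ of one of two kinds:
\begin{itemize}
\item $\phi$ has a nonnegative density in $C_c((0,\infty)\times\R^d)$;
\item $\beta=1$ and $\phi=\delta_t\otimes\psi(x)\ud x$, with $t>0$ and $0\le\psi\in C_c(\R^d)$.
\end{itemize}
The corresponding {\it local average} of the solution is $X_\ep:=\int u_\ep\,\ud\phi$.

\section{Main results}\label{Sec:Main}

\subsection{Moment asymptotics}

Since $d<2\alpha$, the space $H^{\alpha/2}(\R^d)$ embeds in $L^4(\R^d)$. Define
\begin{equation}\label{E:L}
L:=\sup_{v\ne0}\frac{\|v\|_{L^4}^4}{\left(\int(1+a(k))|\hat v(k)|^2\,\db k\right)^2}
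\qquad\text{and}\qquad c_*:=\frac{2L}{\Theta}.
\end{equation}
The supremum is the same over real and over complex functions, because $\|v\|_{L^4}^2\le\|\Re v\|_{L^4}^2+\|\Im v\|_{L^4}^2$. Both $L$ and $\Theta$ are proportional to $\nu^{-d/\alpha}$, so $c_*$ depends only on $(\alpha,\beta,d)$.

\begin{theorem}\label{T:Moments}
Assume \eqref{E:Cases} and \eqref{E:Window}. Then $\limsup_{\ep\to0}\EE|X_\ep|^p<\infty$ for all $p\ge1$, and
\[
\lim_{p\to\infty}\frac1p\log\log\Big(\liminf_{\ep\to0}\EE|X_\ep|^p\Big)
=\lim_{p\to\infty}\frac1p\log\log\Big(\limsup_{\ep\to0}\EE|X_\ep|^p\Big)=c_* .
\]
In particular, $X_\ep$ is tight as $\ep\to0$, and every limit point $X$ in law satisfies
\[
\EE|X|^p=\exp\left(e^{(c_*+o(1))p}\right)\qquad\text{as }p\to\infty .
\]
\end{theorem}

We prove this theorem in Section \ref{Sec:Moments}.

\begin{remark}\label{R:Const}
For $\alpha=2$ the constant can be evaluated; see Appendix \ref{Sec:App}.
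\begin{enumerate}
\item[(1)] If $d=1$ and $\beta=2/3$, then $c_*=3\sqrt3\,\pi/4$.
\item[(2)] If $d=2$ and $\beta=1$, then $c_*=8\pi/\|Q\|_{L^2}^2\approx2.148$. Here $Q$ is the {\it Townes soliton}, the positive radial $H^1$ solution of $\Delta Q-Q+Q^3=0$ in $\R^2$, for which $\|Q\|_{L^2}^2\approx11.70$.
\end{enumerate}
\end{remark}

\subsection{Upper tails}

\begin{theorem}\label{T:Tail}
Under the assumptions of Theorem \ref{T:Moments}, every limit point $X$ satisfies
\begin{equation}\label{E:Tail1}
\limsup_{y\to\infty}\frac{\log\PP(|X|>y)}{\log y\,\log\log y}=-\frac1{c_*}.
\end{equation}
If $\beta=1$, then $X\ge0$ and
\begin{equation}\label{E:Tail2}
\lim_{y\to\infty}\frac{\log\PP(X>y)}{\log y\,\log\log y}=-\frac1{c_*}.
\end{equation}
\end{theorem}

We prove this theorem in Section \ref{Sec:Tail}.

\subsection{Case $d=2$: the stochastic heat flow and the Bose gas}\label{Sub:2d}

Let $d=2$ and $\nu=1$, and let $\Lambda$ be the autocorrelation of a smooth, compactly supported probability density. By \cite{Tsai}, the propagator of the mollified equation converges in law to the critical stochastic heat flow $\mathsf Z_{s,t}(\ud x,\ud y)$ with parameter $\log\gamma$. Its mean is the heat kernel, so $u_0$ may be truncated with a uniformly small error in $L^1(\Omega)$. Hence Theorems \ref{T:Moments} and \ref{T:Tail} apply to $X=\iint u_0(x)\psi(y)\mathsf Z_{0,t}(\ud x,\ud y)$, and they give
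\[
\log\log\EE X^p\sim\frac{8\pi}{\|Q\|_{L^2}^2}\,p,\qquad
\log\PP(X>y)\sim-\frac{\|Q\|_{L^2}^2}{8\pi}\log y\,\log\log y .
\]

By \cite{GQT}, the semigroups generated on $L^2(\R^{2N})$ by
\[
\cH_N^\ep=-\frac12\sum_{i=1}^N\Delta_i-\lambda_\ep^2\sum_{i<j}\Lambda_\ep(x_i-x_j)
\]
converge strongly to $e^{-t\cH_N}$. The operator $\cH_N$ is self-adjoint and bounded below, and it is the Hamiltonian of $N$ particles with point interaction. The {\it binding energy} $\cB_N$ is minus the bottom of its spectrum on symmetric functions. One has $\cB_2=\gamma$.

\begin{theorem}\label{T:Bose}
The binding energies satisfy
\[
\lim_{N\to\infty}\left(\frac{\cB_N}{\cB_2}\right)^{1/N}=\exp\left(\frac{8\pi}{\|Q\|_{L^2}^2}\right)\approx8.567 .
\]
\end{theorem}

We prove this theorem in Section \ref{Sec:Bose}.

\begin{remark}
Some questions are not settled here. The prediction in \cite{HS} is phrased in terms of the ratios $\cB_{N+1}/\cB_N$; we prove it for their geometric means. For $\beta<1$ we obtain only the upper limit \eqref{E:Tail1}. For $d=1$ we do not discuss the uniqueness of the limit point. Finally, the method does not cover $\beta\in(1,2)$, where $\hat Y$ is not completely monotone in time.
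\end{remark}

\section{Moment formulas}\label{Sec:Mom}

\subsection{Diagrams and comparison}

Let $J\ge0$ be bounded. Let $g\ge0$ vanish for large times, with $\sup_s\|g(s,\cdot)\|_{L^1}<\infty$. Set
\[
M^J(g)=\sum_{n\ge1}\lambda_\ep^n\int_{0<s_1<\dots<s_n}J(s_1,y_1)\prod_{l=1}^{n-1}Y(s_{l+1}-s_l,y_{l+1}-y_l)\,g(s_n,y_n)\prod_{l=1}^nW_\ep(\ud s_l,\ud y_l).
\]
Since $\Lambda_\ep$ is bounded and $\|Y(t,\cdot)\|_{L^1}=t^{\beta-1}/\Gamma(\beta)$, the $n$-th term has variance at most $C_\ep^n/\Gamma(1+(2\beta-1)n)$. By hypercontractivity the series converges in every $L^p(\Omega)$. The chaos expansion of $u_\ep$ gives
\begin{equation}\label{E:X}
X_\ep=\int J_0\,\ud\phi+M^{J_0}(g_\phi),\qquad g_\phi(s,y)=\int_{t>s}Y(t-s,x-y)\,\phi(\ud t,\ud x).
\end{equation}

The moments are given by the diagram formula for multiple integrals; see, e.g., \cite{HW}. Take $N$ copies of the series, called {\it particles}. Then $\EE[M^J(g)^N]$ is the sum over all pairings of integration points that belong to different particles. A pair of points $(s,y)$, $(s',y')$ is called a {\it collision}, and it carries the factor $\lambda_\ep^2\delta_0(s-s')\Lambda_\ep(y-y')$. All terms are nonnegative. Therefore
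\begin{equation}\label{E:Mono}
\EE\big[(b+M^J(g))^N\big]\ \text{is nondecreasing in each of }b\ge0,\ J\ge0,\ g\ge0 .
\end{equation}

Fix a ball $B$ centered at the origin on which $Y(1,\cdot)\ge c$, and put
\[
\mu_N(T)=\big\|M^1(\one_{[0,T]\times B})\big\|_N .
\]

\begin{lemma}\label{L:Comp}
Let $N$ be even.
\begin{enumerate}
\item[(a)] If $0\le J\le1$ and $0\le g(s,y)\le\one_{[0,T]}(s)(1+|y|)^{-d-\alpha}$, then $\|M^J(g)\|_N\le C\mu_N(T)$, with $C$ independent of $T$.
\item[(b)] There are $T_1,T_2>0$, depending on $\phi$, such that $c\mu_N(T_1)\le\|X_\ep\|_N\le C(1+\mu_N(T_2))$.
\end{enumerate}
\end{lemma}

\begin{proof}
We have $(1+|y|)^{-d-\alpha}\le\sum_jc_j\one_{B+x_j}(y)$ for suitable points $x_j$ and a summable sequence $c_j$. Now (a) follows from \eqref{E:Mono}, Minkowski's inequality and the translation invariance of the noise. By \eqref{E:Y}, $g_\phi\le C\one_{[0,T_2]}(s)(1+|y|)^{-d-\alpha}$, which gives the upper bound in (b). The function $g_\phi$ is continuous for small $s$, and $g_\phi(0,\cdot)\not\equiv0$. Hence $g_\phi\ge c\one_{[0,T_1]\times B'}$ for some ball $B'$. Covering $B$ by finitely many translates of $B'$ gives the lower bound.
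\end{proof}

\subsection{Momenta and energies}

There are positive measures $\sigma_k$ on $[0,\infty)$, given in Appendix \ref{Sec:App}, such that
\begin{equation}\label{E:Spec}
\hat Y(t,k)=\int e^{-t\omega}\sigma_k(\ud\omega),\qquad\int\frac{\sigma_k(\ud\omega)}{z+\omega}=\frac1{z^\beta+a(k)}\qquad(t,z>0).
\end{equation}
For $\beta=1$, simply $\sigma_k=\delta_{a(k)}$. The state of a particle is a point $q=(k,\omega)$ of $\XX=\R^d\times[0,\infty)$. We call $k$ its {\it momentum} and $\omega$ its {\it energy}, and we give $\XX$ the measure $\fm(\ud q)=\db k\,\sigma_k(\ud\omega)$.

For $P\in\R^d$, let $\fm_P$ be the measure $\db k\,\sigma_k(\ud\omega)\sigma_{P-k}(\ud\omega')$ on pairs of states $((k,\omega),(P-k,\omega'))$. Thus $\fm\otimes\fm=\int\fm_P\,\db P$. By the Cauchy--Schwarz inequality and \eqref{E:Theta}, $\int e^{-t\omega-t'\omega'}\ud\fm_P\le\Theta(tt')^{-1/2}$. It follows that
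\begin{equation}\label{E:Pair}
\fm_P\{\omega\le E,\ \omega'\le E'\}\le e^2\Theta\sqrt{EE'}\qquad\text{for all }P\in\R^d,\ E,E'>0 .
\end{equation}

Let $N\ge2$. The letters $I,J$ will now denote two-element subsets of $\{1,\dots,N\}$, called {\it pairs}. For $z>0$ and $I=\{i<j\}$, consider the following functions on $\XX^N$:
\[
H=\sum_{l=1}^N\omega_l,\quad F=e^{-H},\quad S=z+H,\quad\omega_I=\omega_i+\omega_j,\quad S_I=S-\omega_I,\quad P_I=k_i+k_j .
\]
For $\Psi\ge0$ on $\XX^N$, define
\[
\tau_I\Psi(\mathbf q)=\int\Psi(\mathbf q')\,\fm_{P_I}(\ud q_i',\ud q_j'),\qquad
V_I\Psi(\mathbf q)=\lambda_\ep^2\int\hat\Lambda(\ep(k_i-k_i'))\Psi(\mathbf q')\,\fm_{P_I}(\ud q_i',\ud q_j'),
\]
where $\mathbf q'$ is $\mathbf q$ with $(q_i,q_j)$ replaced by $(q_i',q_j')$.

We shall work with two auxiliary random variables. Let $Y_1(s,y)=Y(1+s,y)$ and $g_t(s,y)=Y(t+1-s,y)\one_{[0,t]}(s)$, and put
\[
\cZ(t)=Y(t+2,0)+M^{Y_1}(g_t),\qquad\cZ^\flat(t)=1+M^1(g_t).
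\]
These are the values at $(t+1,0)$ of two solutions for which the noise acts only during $[0,t]$. The first has a point source at $(-1,0)$, and the second has the initial value $1$.

Order the collisions of a diagram in time, take Fourier transforms in space, and insert \eqref{E:Spec} for each factor $\hat Y$. The diagram formula becomes
\begin{equation}\label{E:Mom}
\EE\,\cZ(t)^N=\langle F,\Phi_t\rangle,\qquad\EE\,\cZ^\flat(t)^N=\Phi_t(\mathbf 0).
\end{equation}
Here the inner product is that of $L^2(\fm^{\otimes N})$, the point $\mathbf 0$ has all momenta and energies equal to zero, and
\begin{equation}\label{E:Phi}
\Phi_t=\sum_{n\ge0}\ \sum_{I_1,\dots,I_n}\ \int_{0<s_1<\dots<s_n<t}e^{-s_1H}V_{I_1}e^{-(s_2-s_1)H}\cdots V_{I_n}e^{-(t-s_n)H}F\,\ud s .
\end{equation}
Since $\hat\Lambda\ge0$, all terms are again nonnegative, and they may be rearranged freely.

\subsection{Repeated collisions of one pair}

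Write $\Phi_t=\sum_{m\ge0}\Phi_{m,t}$, where $\Phi_{m,t}$ collects the words $(I_1,\dots,I_n)$ that consist of exactly $m$ maximal runs of equal pairs. Take the Laplace transform and sum over the lengths of the runs. This gives
\begin{equation}\label{E:Resum}
\int_0^\infty e^{-zt}\Phi_{m,t}\,\ud t=\sum_{I_1\ne I_2\ne\dots\ne I_m}S^{-1}\mathsf T_{I_1}S^{-1}\cdots\mathsf T_{I_m}S^{-1}F,\qquad
\mathsf T_I=\sum_{n\ge0}V_I(S^{-1}V_I)^n,
\end{equation}
where only consecutive pairs are required to differ.

To describe $\mathsf T_I$, put
\[
w(z,P,k)=\iint\frac{\sigma_k(\ud\omega)\sigma_{P-k}(\ud\omega')}{z+\omega+\omega'}=\int_0^\infty e^{-zt}\hat Y(t,k)\hat Y(t,P-k)\,\ud t .
\]
In the space $L^2(\Lambda(x)\ud x)$, let $e_k(x)=e^{ik\cdot x}$, and let $\Pi_k$ be the projection on this unit vector. Then $\langle e_k,e_{k'}\rangle=\hat\Lambda(k-k')$. Hence $\mathsf T_I$ has the same form as $V_I$, with $\lambda_\ep^2\hat\Lambda(\ep(k_i-k_i'))$ replaced by $\cT_\ep(S_I,P_I;k_i,k_i')$, where
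\[
\cT_\ep(z,P;k,k')=\sum_{n\ge0}\lambda_\ep^{2n+2}\langle e_{\ep k},K_\ep(z,P)^ne_{\ep k'}\rangle,\qquad
K_\ep(z,P)=\int w(z,P,k)\,\Pi_{\ep k}\,\db k .
\]

\begin{lemma}\label{L:Two}
Let $z>\gamma$. Then
\begin{equation}\label{E:Tsup}
\limsup_{\ep\to0}\ \sup_{z'\ge z}\ \sup_{P,k,k'}\cT_\ep(z',P;k,k')\le\frac1{\Theta\log(z/\gamma)} .
\end{equation}
Moreover, for all $P,k,k'$, and with $C$ independent of $\gamma$ and $z$,
\begin{equation}\label{E:Tinf}
\lim_{\ep\to0}\cT_\ep(z,P;k,k')\ge\frac1{\Theta\log(z/\gamma)+C|P|z^{-\beta/\alpha}} .
\end{equation}
\end{lemma}

\begin{proof}
By scaling, $w(z,0,k)\le w(0,0,k)=C|k|^{-d}$. We also have $\|\Pi_k-\Pi_0\|\le C|k|$, and $\int\Pi_k\,\db k\le\Lambda(0)$ by Plancherel's identity. Use the first of these two bounds for $|k|\le1/\ep$ and the second for $|k|>1/\ep$. We get, in operator norm,
\[
K_\ep(z,0)=b_\ep\Pi_0+O(1),\qquad b_\ep=\int_{|k|\le1/\ep}w(z,0,k)\,\db k\longrightarrow\infty .
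\]
So for small $\ep$ the norm of $K_\ep(z,0)$ is an eigenvalue, with a unit eigenvector $\chi_\ep$ that tends to $e_0$. Consequently,
\[
\|K_\ep(z,0)\|=\langle e_0,K_\ep(z,0)e_0\rangle+o(1)=\int_0^\infty e^{-zt}\|Y(t,\cdot)*\Lambda_\ep\|_{L^2}^2\,\ud t+o(1).
\]
By \eqref{E:Window}, \eqref{E:Theta} and dominated convergence,
\begin{equation}\label{E:Gap}
\lambda_\ep^{-2}-\|K_\ep(z,0)\|\longrightarrow\Theta\int_0^\infty\frac{e^{-\gamma t}-e^{-zt}}t\,\ud t=\Theta\log(z/\gamma).
\end{equation}
For $z'\ge z$ we have $0\le2w(z',P,k)\le w(z,0,k)+w(z,0,k-P)$. Since multiplication by $e_{\ep P}$ is unitary, $\|K_\ep(z',P)\|\le\|K_\ep(z,0)\|$. Summing the geometric series gives \eqref{E:Tsup}.

Next, $|x|Y(1,x)$ is square integrable by \eqref{E:Y}, because $\alpha\ge1$. By the Cauchy--Schwarz inequality and Plancherel's identity,
\[
\int|w(z,0,k)-w(z,P,k)|\,\db k\le|P|\int_0^\infty e^{-zt}\|Y(t,\cdot)\|_{L^2}\big\||x|Y(t,x)\big\|_{L^2}\ud t\le C|P|z^{-\beta/\alpha}.
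\]
Dominated convergence shows that $K_\ep(z,0)-K_\ep(z,P)\to b\,\Pi_0$ in norm, for a real number $b$ with $|b|\le C|P|z^{-\beta/\alpha}$. Put $\Upsilon=\Theta\log(z/\gamma)+b$. Then
\[
(\lambda_\ep^{-2}-K_\ep(z,P))\chi_\ep=\Upsilon e_0+o(1).
\]
The operators $R_\ep=(\lambda_\ep^{-2}-K_\ep(z,P))^{-1}$ are positive and uniformly bounded for small $\ep$, by \eqref{E:Gap}. Applying $R_\ep$ gives $e_0=\Upsilon R_\ep e_0+o(1)$. Hence $\Upsilon>0$ and $\cT_\ep(z,P;k,k')=\langle e_{\ep k},R_\ep e_{\ep k'}\rangle\to1/\Upsilon$.
\end{proof}

\section{The exchange operator}\label{Sec:A}

Consider families $\xi=(\xi_I)$ of functions on $\XX^N$ such that $\xi_I$ depends only on $P_I$ and on $(q_l)_{l\notin I}$. Set
\[
\|\xi\|^2=\sum_I\int|\xi_I|^2\,\db P_I\prod_{l\notin I}\fm(\ud q_l).
\]
We use only {\it symmetric} families, that is, those invariant under relabeling of the particles. An example is $\tau\Psi=(\tau_I\Psi)$ for a symmetric function $\Psi$. Note that $\langle\tau\Psi,\xi\rangle=\int\Psi\sum_I\xi_I\,\ud\fm^{\otimes N}$. The {\it exchange operator} is defined by $(\sA\xi)_I=\sum_{J\ne I}\tau_I(S^{-1}\xi_J)$. For real families this means
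\begin{equation}\label{E:A}
\langle\xi,\sA\xi'\rangle=\sum_{I\ne J}\int_{\XX^N}\frac{\xi_I\,\xi'_J}{S}\,\ud\fm^{\otimes N}.
\end{equation}
It depends on $N$ and $z$, but not on $\ep$ or $\gamma$.

\begin{proposition}\label{P:A}
For all $N\ge2$ and $z>0$, we have $\|\sA\|\le A_N:=2LN+CN^{9/10}$, where $C$ does not depend on $z$.
\end{proposition}

The proof rests on two lemmas. The first transfers the Sobolev inequality to $L^2(\fm)$. For $f$ with $\int(1+\omega)|f|^2\ud\fm<\infty$, define $v_f$ by $\hat v_f(k)=\int f(k,\omega)\sigma_k(\ud\omega)$. By Plancherel's identity,
\begin{equation}\label{E:L4}
\|v_f\|_{L^4}^4=\int\Big|\int f\otimes f\,\ud\fm_P\Big|^2\db P .
\end{equation}

\begin{lemma}\label{L:One}
For all such $f$,
\[
\|v_f\|_{L^4}^4\le4L\,\|f\|^2\langle f,\omega f\rangle .
\]
The constant $4L$ cannot be improved, even for bounded nonnegative $f$ with bounded support.
\end{lemma}

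\begin{proof}
By \eqref{E:Crit}, rescaling \eqref{E:L} gives, for every $z>0$,
\[
\|v\|_{L^4}^4\le\frac Lz\Big(\int(z^\beta+a(k))|\hat v(k)|^2\,\db k\Big)^2 .
\]
By \eqref{E:Spec} and the Cauchy--Schwarz inequality, $(z^\beta+a(k))|\hat v_f(k)|^2\le\int(z+\omega)|f|^2\sigma_k(\ud\omega)$. Hence $\|v_f\|_{L^4}^4\le Lz^{-1}(z\|f\|^2+\langle f,\omega f\rangle)^2$, and we minimize in $z$.

Conversely, let $v$ be nearly optimal in \eqref{E:L}. We may assume that $\hat v\ge0$, since replacing $\hat v$ by $|\hat v|$ does not decrease $\|v\|_{L^4}$. Take $f=(1+a(k))\hat v(k)/(1+\omega)$. Then $v_f=v$ and
\[
4\|f\|^2\langle f,\omega f\rangle\le\langle f,(1+\omega)f\rangle^2=\Big(\int(1+a(k))\hat v(k)^2\,\db k\Big)^2 .
\]
Finally, truncate $f$ and use monotone convergence in \eqref{E:L4}.
\end{proof}

The second lemma extends this inequality to $N$ particles, with the same constant, when the colliding particles have bounded energy. For $E>0$ and $I=\{i,j\}$, put $\tau_I^E\Psi=\tau_I(\one_{\{\omega_i\le E,\,\omega_j\le E\}}\Psi)$. This operator is bounded by \eqref{E:Pair}.

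\begin{lemma}\label{L:MF}
For every $E>0$ and every symmetric $\Psi\in L^2(\fm^{\otimes N})$,
\[
\|\tau^E\Psi\|^2\le2LN\langle\Psi,H\Psi\rangle+CNE\|\Psi\|^2 .
\]
\end{lemma}

\begin{proof}
For $x\in\R^d$, let $b_x(q)=e^{-ik\cdot x}\one_{\{\omega\le E\}}$, and let $G_x$ be the operator $f\mapsto\langle b_x,f\rangle b_x$ on $L^2(\fm)$. Write $G_x^{(i)}$ for $G_x$ acting on the $i$-th particle. By Plancherel's identity,
\[
\|\tau^E\Psi\|^2=\sum_{i<j}\int\langle\Psi,G_x^{(i)}G_x^{(j)}\Psi\rangle\,\ud x .
\]
We have $\|b_x\|^2\le eY(1/E,0)\le CE^\beta$ and $\int G_x\ud x\le\sup_k\sigma_k([0,E])\le CE^{1-\beta}$. Together with Lemma \ref{L:One}, applied to $f\one_{\{\omega\le E\}}$, this gives
\begin{equation}\label{E:Hyp}
\int\|G_xf\|^2\ud x\le CE\|f\|^2,\qquad\int\langle f,G_xf\rangle^2\ud x\le4L\|f\|^2\langle f,\omega f\rangle .
\end{equation}

Let $\mathcal V$ be a finite-dimensional subspace of $L^2((1+\omega)\fm)$. Let $\tilde\omega$ and $\tilde G_x$ be the compressions of $\omega$ and $G_x$ to $\mathcal V$, for the inner product of $L^2(\fm)$. With an auxiliary real space-time white noise $W'$, solve the linear It\^o equation
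\[
\ud f_t=-2LN\,\tilde\omega f_t\,\ud t+\int_{\R^d}\tilde G_xf_t\,W'(\ud t,\ud x),\qquad f_0\in\mathcal V .
\]
By It\^o's formula, $\frac{\ud}{\ud t}\EE\|f_t\|^N$ equals
\[
\frac N2\,\EE\left[\|f_t\|^{N-2}\left(-4LN\langle f_t,\omega f_t\rangle+\int\|\tilde G_xf_t\|^2\ud x+\frac{N-2}{\|f_t\|^2}\int\langle f_t,G_xf_t\rangle^2\ud x\right)\right].
\]
By \eqref{E:Hyp}, this is at most $CNE\,\EE\|f_t\|^N$. It\^o's formula also gives $\EE f_t^{\otimes N}=e^{t\mathcal L}f_0^{\otimes N}$, where
\[
\mathcal L=-2LN\sum_i\tilde\omega^{(i)}+\sum_{i<j}\int\tilde G_x^{(i)}\tilde G_x^{(j)}\ud x
\]
is self-adjoint. Thus $\|e^{t\mathcal L}f_0^{\otimes N}\|\le\EE\|f_t\|^N\le e^{CNEt}\|f_0\|^N$ for all $t$. The vectors $f_0^{\otimes N}$ span the symmetric part of $\mathcal V^{\otimes N}$, so $\mathcal L\le CNE$ on that space. This is the claim for symmetric $\Psi\in\mathcal V^{\otimes N}$. The general case follows by density.
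\end{proof}

\begin{proof}[Proof of Proposition \ref{P:A}]
The kernel in \eqref{E:A} is symmetric and nonnegative. It therefore suffices to bound $\langle\xi,\sA\xi\rangle$ for $\xi\ge0$. We use Schur's test in the following form. Given sets $\mathcal R_{IJ}\subset\XX^N$ and positive functions $h_{IJ}$, the Cauchy--Schwarz inequality gives
\begin{equation}\label{E:Schur}
\sum_{I,J}\int_{\mathcal R_{IJ}}\frac{\xi_I\xi_J}S\,\ud\fm^{\otimes N}\le\sqrt{U_1U_2}\,\|\xi\|^2,
\end{equation}
where
\[
U_1=\sup\sum_J\int\one_{\mathcal R_{IJ}}\frac{h_{IJ}}{S}\,\ud\fm_{P_I},\qquad
U_2=\sup\sum_I\int\one_{\mathcal R_{IJ}}\frac{1}{h_{IJ}S}\,\ud\fm_{P_J}.
\]
In $U_1$ we integrate over the states of the two particles of $I$, and the supremum is over $I$, $P_I$ and the other states. The same applies to $U_2$, with $J$ in place of $I$.

Put $\theta=19/20$ and $\delta=N^{-1/4}$. Splitting the energies into dyadic intervals and using \eqref{E:Pair}, we obtain, for all $P$, $E>0$ and $0<\kappa\le1$,
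\begin{align}
\int\frac{\omega^{-1/4}}{E+\omega+\omega'}\,\ud\fm_P&\le CE^{-1/4},\label{E:E1}\\
\int_{\{\min(\omega,\omega')\le\kappa(\omega+\omega')\}}\frac{(\omega+\omega')^{-\theta}}{E+\omega+\omega'}\,\ud\fm_P&\le C\sqrt\kappa\,E^{-\theta},\label{E:E2}\\
\int_{\{\omega+\omega'\le E\}}(\omega+\omega')^{-\theta}\,\ud\fm_P&\le CE^{1-\theta}.\label{E:E3}
\end{align}
We divide \eqref{E:A} into three parts.

{\bigskip\noindent\bf Case I: $I$ and $J$ share a particle.}\quad
For $I=\{i,l\}$ and $J=\{j,l\}$, take $h_{IJ}=(\omega_j/\omega_i)^{1/4}$. By \eqref{E:E1} and H\"older's inequality,
\[
U_1\le C\sup S_I^{-1/4}\sum_{j\notin I}\omega_j^{1/4}\le CN^{3/4}.
\]
The same bound holds for $U_2$. This part is at most $CN^{3/4}\|\xi\|^2$.

{\bigskip\noindent\bf Case II: $I\cap J=\emptyset$ and $\max(\omega_I,\omega_J)>\delta S$.}\quad
At the cost of a factor $2$, we may assume that $\omega_J\le\omega_I$. Take $h_{IJ}=(\omega_J/\omega_I)^\theta$. We have
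\[
\sum_{J:\,J\cap I=\emptyset}\omega_J^\theta\le N\sum_{j\notin I}\omega_j^\theta\le N^{2-\theta}S_I^\theta .
\]
Hence \eqref{E:E2} gives $U_1\le C\sqrt\kappa\,N^{2-\theta}$ if the smaller energy in $I$ is at most $\kappa\omega_I$ on $\mathcal R_{IJ}$. By \eqref{E:E3} with $E=\omega_I$, each pair $I$ contributes at most $C\omega_I/S_J$ to $U_2$. We distinguish two regions.

In the first region, the smaller energy in $I$ is at most $N^{-1/2}\omega_I$. Then $U_1\le CN^{7/4-\theta}$. Also $U_2\le CN$, because each particle belongs to fewer than $N$ pairs.

In the second region, both energies in $I$ exceed $N^{-1/2}\omega_I\ge N^{-3/4}S_J$. At most $N^{3/4}$ particles outside $J$ have an energy above $N^{-3/4}S_J$. So each particle belongs to at most $N^{3/4}$ of the pairs that contribute to $U_2$, and $U_2\le CN^{3/4}$. Taking $\kappa=1$ gives $U_1\le CN^{2-\theta}$.

In both regions, $U_1U_2\le CN^{11/4-\theta}=CN^{9/5}$. This part is at most $CN^{9/10}\|\xi\|^2$.

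{\bigskip\noindent\bf Case III: $I\cap J=\emptyset$ and $\omega_I,\omega_J\le\delta S$.}\quad
This part is at most $\int\Xi^2S^{-1}\ud\fm^{\otimes N}$, where $\Xi=\sum_I\xi_I\one_{\{\omega_I\le\delta S\}}$ is a symmetric function. For $r>0$, let
\[
\Sigma_r=\{r\le S<er\},\qquad\xi_I^r=\xi_I\one_{\{(1-\delta)r\le S_I<er\}},\qquad E=e\delta r .
\]
On $\Sigma_r\cap\{\omega_I\le\delta S\}$ we have $\xi_I=\xi_I^r$ and $\omega_I\le E$. Let $\Psi\ge0$ be symmetric, square integrable and supported in $\Sigma_r$. Then $E\|\Psi\|^2\le e\delta\langle\Psi,S\Psi\rangle$, and Lemma \ref{L:MF} gives
\[
\langle\Psi,\Xi\rangle^2\le\langle\tau^E\Psi,\xi^r\rangle^2\le(2L+C\delta)N\,\langle\Psi,S\Psi\rangle\,\|\xi^r\|^2 .
\]
Taking for $\Psi$ truncations of $\one_{\Sigma_r}\Xi/S$, we deduce that
\[
\int_{\Sigma_r}\frac{\Xi^2}S\,\ud\fm^{\otimes N}\le(2L+C\delta)N\|\xi^r\|^2 .
\]
Integrate this inequality over $(0,\infty)$ against $\ud r/r$. The result is
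\[
\int\frac{\Xi^2}S\,\ud\fm^{\otimes N}\le(2L+C\delta)N\Big(1+\log\frac1{1-\delta}\Big)\|\xi\|^2\le(2LN+CN^{3/4})\|\xi\|^2 .
\]
Adding the three parts proves the proposition.
\end{proof}

\section{Proof of Theorem \ref{T:Moments}}\label{Sec:Moments}

Let $D_{m,t}$ be the term $n=m$ of \eqref{E:Phi}, with each $V_I$ replaced by $\tau_I$ and with consecutive pairs required to differ. Put $\zeta=\tau(S^{-1}F)$. For $m\ge1$,
\begin{equation}\label{E:D}
\int_0^\infty e^{-zt}\langle F,D_{m,t}\rangle\,\ud t=\langle\zeta,\sA^{m-1}\zeta\rangle .
\end{equation}
For $f=e^{-\omega}$ we have $\|f\|^2=Y(2,0)$ and $v_f=Y(1,\cdot)\in L^4$. So by \eqref{E:L4}, $\|F\|+\|\zeta\|\le C^N$ for $z\ge1/2$. Let $G_\ep(z)$ be the supremum in \eqref{E:Tsup}. Since $S_I\ge z$, formula \eqref{E:Resum} gives, at every point of $\XX^N$,
\begin{equation}\label{E:PhiD}
\int_0^\infty e^{-zt}\Phi_{m,t}\,\ud t\le G_\ep(z)^m\int_0^\infty e^{-zt}D_{m,t}\,\ud t .
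\end{equation}
By Proposition \ref{P:A}, for $z\ge1/2$ and $m\ge1$,
\begin{equation}\label{E:Term}
\int_0^\infty e^{-zt}\langle F,\Phi_{m,t}\rangle\,\ud t\le C^NG_\ep(z)^mA_N^{m-1}.
\end{equation}
For $m=0$ the left side is at most $C^N$. Summing over $m$ and using \eqref{E:Tsup}, we obtain the first of three lemmas.

\begin{lemma}\label{L:Up}
If $z\ge1$ and $\Theta\log(z/\gamma)\ge A_N+1$, then
\[
\limsup_{\ep\to0}\int_0^\infty e^{-zt}\,\EE\,\cZ(t)^N\ud t\le C^N,
\]
with $C$ independent of $z$ and $\gamma$.
\end{lemma}

From now on $\eta\in(0,1/20)$ is fixed, and constants may depend on it. A constant initial value is not square integrable. We deal with it by shifting the momenta.

\begin{lemma}\label{L:Flat}
For each $\gamma>0$ there are numbers $z_N$ with $\limsup_NN^{-1}\log z_N\le e^{2\eta}(1-\eta)^{-2}c_*$ such that, for large $N$,
\[
\limsup_{\ep\to0}\int_0^\infty e^{-z_Nt}\,\EE\,\cZ^\flat(t)^N\ud t\le C^N .
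\]
\end{lemma}

\begin{proof}
In this proof, a prime marks the objects obtained by replacing $\nu$ with $(1-\eta)\nu$. Clearly $L'\le(1-\eta)^{-2}L$. For $|\ell|\le1$ we have $(1-\eta)a(k+\ell)\le a(k)+C$. By \eqref{E:FY} and \eqref{E:LogConv},
\begin{equation}\label{E:Shift}
\hat Y(s,k)\le e^{Cs^\beta}\hat Y'(s,k+\ell)\le e^{\eta+Cs}\,\hat Y'(s,k+\ell)\qquad(s>0,\ |\ell|\le1).
\end{equation}
The case $k=0$ shows that $1\le e^{Cs}\hat Y'(s,\ell)$ for $s\ge1$ and $|\ell|\le1$.

Integrate out the energies in $\langle F,D_{m,t}\rangle$. What remains is a sum over words of integrals over the collision times, the $m$ momentum transfers and the initial momenta $\ell_1,\dots,\ell_N$. The collisions of the $i$-th particle cut $[-1,t+1]$ into segments. A segment of length $s$ contributes the factor $\hat Y(s,\ell_i+k)$, where $k$ is the sum of the momenta transferred to that particle so far.

The number $D_{m,t}(\mathbf0)$ is given by the same expression, with all $\ell_i=0$ and with the factor of the first segment of each particle replaced by $1$. These first segments have length at least $1$, and there are $2m$ other segments. Apply \eqref{E:Shift} to the other segments, and the bound that follows it to the first ones. Then average over $|\ell_i|\le1$. We get
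\[
D_{m,t}(\mathbf0)\le e^{2\eta m}e^{CN(t+2)}\langle F,D'_{m,t}\rangle' .
\]
If $z\ge CN+1$, then \eqref{E:Mom}, \eqref{E:PhiD} and \eqref{E:D} yield
\[
\int_0^\infty e^{-zt}\,\EE\,\cZ^\flat(t)^N\ud t\le C^N\Big(1+\sum_{m\ge1}\big(e^{2\eta}G_\ep(z)\big)^m(A_N')^{m-1}\Big).
\]
By \eqref{E:Tsup}, it suffices to define $z_N$ by $\Theta\log(z_N/\gamma)=e^{2\eta}(A_N'+1)$.
\end{proof}

For the lower bound we use the window parameter
\begin{equation}\label{E:gammaN}
\gamma_N=e^{-(1-4\eta)c_*N},
\end{equation}
and show that the $N$-th moment then grows at a rate that does not vanish as $N\to\infty$.

\begin{lemma}\label{L:Low}
Let $N$ be large and $\gamma=\gamma_N$. Then for every $T\ge N^2$,
\[
\liminf_{\ep\to0}\int_0^Te^{-t}\,\EE\,\cZ(t)^N\ud t\ge e^{\eta T/4}.
\]
\end{lemma}

\begin{proof}
By Lemma \ref{L:One}, there is a bounded $f\ge0$, supported in a set $\mathcal D=\{|k|\le R,\ \omega\le R\}$, such that $\|f\|=1$ and $\|v_f\|_{L^4}^4\ge4L(1-\eta)\langle f,\omega f\rangle$. Take $z=1$, $\Psi=f^{\otimes N}$ and $\xi=\tau\Psi$. By \eqref{E:L4}, $\|\xi\|^2=\binom N2\|v_f\|_{L^4}^4$.

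Let $\sA_{\mathcal D}$ be defined by \eqref{E:A} with the integral restricted to $\mathcal D^N$. Since $\|\xi\|^2=\int\Psi\sum_I\xi_I\,\ud\fm^{\otimes N}$, the Cauchy--Schwarz inequality gives
\[
\int_{\mathcal D^N}\frac{(\sum_I\xi_I)^2}S\,\ud\fm^{\otimes N}\ge\frac{\|\xi\|^4}{\langle\Psi,S\Psi\rangle}=\frac{\|\xi\|^4}{1+N\langle f,\omega f\rangle}.
\]
The diagonal terms of the square contribute at most $e^2\Theta R\|\xi\|^2$, by \eqref{E:Pair}. Hence, for large $N$,
\begin{equation}\label{E:Ray}
\langle\xi,\sA_{\mathcal D}\xi\rangle\ge(1-2\eta)2LN\,\|\xi\|^2 .
\end{equation}

On $\mathcal D^N$ we have $1\le S_I\le1+NR$ and $|P_I|\le2R$. Recall that $\Theta c_*=2L$. So for large $N$, the limit in \eqref{E:Tinf} is at least $G:=((1-3\eta)2LN)^{-1}$ on this set. Also $S^{-1}F\ge c^N\Psi$. Restrict every configuration in \eqref{E:Resum} to $\mathcal D^N$ and apply Fatou's lemma. For odd $m$ we get
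\[
\liminf_{\ep\to0}\int_0^\infty e^{-t}\langle F,\Phi_{m,t}\rangle\,\ud t\ge c^NG^m\langle\xi,\sA_{\mathcal D}^{m-1}\xi\rangle\ge c^N(1+\eta)^m .
\]
The last step uses \eqref{E:Ray} and Jensen's inequality for the spectral measure of $\xi$.

It remains to remove the large times. For large $N$, \eqref{E:Tsup} gives $\limsup_\ep G_\ep(1/2)A_N\le2$. By \eqref{E:Term} with $z=1/2$,
\[
\limsup_{\ep\to0}\int_T^\infty e^{-t}\langle F,\Phi_{m,t}\rangle\,\ud t\le C^N2^me^{-T/2}.
\]
Choose an odd $m\in[T/2-2,T/2]$. Then the lower limit in the lemma is at least $c^N(1+\eta)^{T/2}-C^N$. This exceeds $e^{\eta T/4}$ when $T\ge N^2$ and $N$ is large.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:Moments}]
Let $N$ be even and large, and fix $T>0$.

For $t\in[T,T+1]$, \eqref{E:Y} and the choice of $B$ give $\one_{[0,T]\times B}\le C_Tg_t$. Hence $\mu_N(T)^N\le C_T^N\,\EE\,\cZ^\flat(t)^N$, by \eqref{E:Mono}. Integrating over $t\in[T,T+1]$ and applying Lemma \ref{L:Flat}, we find
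\begin{equation}\label{E:muUp}
\limsup_{\ep\to0}\mu_N(T)^N\le C_T^Ne^{(T+1)z_N}.
\end{equation}

For the lower bound, apply \eqref{E:Scaling} with $r=\gamma_N/\gamma<1$, and put $T'=T/r$. We mark the quantities for the rescaled equation with a tilde. By \eqref{E:Y}, $\tilde M^1(\one_{[0,T']\times B})=r^{-\beta}M^1(\one_{[0,T]\times r^{\beta/\alpha}B})$, so that $\mu_N(T)\ge r^\beta\tilde\mu_N(T')$. Also by \eqref{E:Y}, $Y_1\le C$ and $g_t\le C(T')^C(1+|y|)^{-d-\alpha}$ for $t\le T'$. Lemma \ref{L:Comp}(a) gives
\[
\sup_{t\le T'}\|\tilde\cZ(t)\|_N\le C(T')^C\big(1+\tilde\mu_N(T')\big).
\]
Since $T'\ge N^2$ and $\log T'=O(N)$, Lemma \ref{L:Low} implies
\begin{equation}\label{E:muLow}
\liminf_{\ep\to0}\log\mu_N(T)^N\ge\frac{\eta\gamma T}4\,e^{(1-4\eta)c_*N}-O(N^2).
\end{equation}

Combine \eqref{E:muUp} and \eqref{E:muLow} with Lemma \ref{L:Comp}(b), and let $\eta\to0$. This proves the two limits along even integers. They extend to real $p$ because $\|X_\ep\|_p$ is nondecreasing in $p$. The statement on limit points follows from uniform integrability.
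\end{proof}

\section{Proof of Theorem \ref{T:Tail}}\label{Sec:Tail}

\begin{proof}[Proof of Theorem \ref{T:Tail}]
Write $s=\log y$. By Theorem \ref{T:Moments} and Markov's inequality with $p=(\log s)/(c_*+\eta)$,
\[
\log\PP(|X|>y)\le e^{(c_*+\eta)p}-ps=s-\frac{s\log s}{c_*+\eta}
\]
for large $s$. So the upper limit in \eqref{E:Tail1} is at most $-1/c_*$. If it were smaller, there would be $b\in(0,c_*)$ with $\PP(|X|>e^s)\le e^{-(s\log s)/b}$ for all large $s$. Integration would then give $\log\log\EE|X|^p\le(b+o(1))p$, contrary to Theorem \ref{T:Moments}. This proves \eqref{E:Tail1}.

Now let $\beta=1$. By the Feynman--Kac formula, the mollified equation has a nonnegative random propagator. In particular, $X_\ep\ge0$ and $\cZ(t)\ge0$. The kernel $Y$ is Gaussian or Cauchy, so there is $c_0\in(0,1]$ such that
\begin{equation}\label{E:Minor}
Y(2,x-x')\ge c_0Y(1,x)Y(1,x')\qquad\text{for all }x,x'.
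\end{equation}

Let $s$ be large, and let $N$ be the smallest integer with $e^{(1-5\eta)c_*N}\ge s$. We rescale by \eqref{E:Scaling} with $r=\gamma_N/\gamma$, and we write $\cZ$ for the variable attached to the rescaled equation. Put $z=e^{5\eta c_*N}$ and $j_*=\lceil zN^2\rceil$. Since $\eta<1/20$, we have $j_*=o(s)$.

{\bigskip\noindent\bf Step 1: a gain in a short time.}\quad
We claim that for every small $\ep$ there are a time $t\le N^2$ and an integer $j\in[1,j_*]$ such that
\begin{equation}\label{E:Gain}
\PP\big(c_0\cZ(t)\ge e^j\big)\ge e^{-(N+1)j}.
\end{equation}
Suppose not. Splitting the expectation according to the integer part of $\log(c_0\cZ(t))$, we get, for all $t\le N^2$,
\[
c_0^N\,\EE\,\cZ(t)^N\le e^N+\sum_{j=1}^{j_*}e^{N-j}+e^{-j_*}\,\EE\,\cZ(t)^{N+1}\le2e^N+e^{-zt}\,\EE\,\cZ(t)^{N+1}.
\]
We have $\Theta\log(z/\gamma_N)=(1+\eta)2LN\ge A_{N+1}+1$. So Lemma \ref{L:Up} gives $\int_0^{N^2}e^{-t}\,\EE\,\cZ(t)^N\ud t\le C^N$ for small $\ep$. For large $N$, this contradicts Lemma \ref{L:Low}.

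{\bigskip\noindent\bf Step 2: repeating the gain.}\quad
Put $n=\lceil(s+N^2)/j\rceil$ and $t_i=i(t+2)$. Let $\mathcal G$ be the $\sigma$-field generated by the rescaled noise on the time intervals $[t_i,t_i+t]$, $0\le i<n$. Then $\bar u=\EE[\tilde u\,|\,\mathcal G]$ solves the rescaled equation with the noise switched off outside these intervals.

Let $\cZ_i$ be the propagator over $[t_i,t_i+t]$, integrated against $Y(1,\cdot)$ in both of its variables. The $\cZ_i$ are independent copies of $\cZ(t)$. If $\bar u(t_i,\cdot)\ge hY(1,\cdot)$, then \eqref{E:Minor} gives $\bar u(t_{i+1},\cdot)\ge hc_0\cZ_iY(1,\cdot)$. Since $\bar u(0,\cdot)\ge cY(1,\cdot)$,
\[
\bar u(t_n,\cdot)\ge c\,Y(1,\cdot)\prod_{i<n}c_0\cZ_i .
\]
By the choice of $N$, the elapsed time $rt_n$ of the original equation tends to zero as $s\to\infty$, uniformly in $t$ and $j$. The function $g_\phi$ of \eqref{E:X} is continuous and positive near $(0,0)$. Therefore
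\[
\EE[X_\ep\,|\,\mathcal G]=\int g_\phi(rt_n,x)\,\bar u(t_n,r^{-1/\alpha}x)\,\ud x\ge c\,r\prod_{i<n}c_0\cZ_i .
\]
If $c_0\cZ_i\ge e^j$ for all $i$, the right side is at least $cre^{s+N^2}\ge y+1$. By Jensen's inequality and \eqref{E:Gain},
\[
\EE(X_\ep-y)_+\ge e^{-(N+1)nj}\ge\exp\big(-(N+1)(s+N^2+j_*)\big).
\]

This bound does not depend on $\ep$, so it holds for $X$ by uniform integrability. Its exponent is asymptotic to $-(s\log s)/((1-5\eta)c_*)$. Finally, for every fixed $p>1$,
\[
\EE(X-y)_+\le\|X\|_p\,\PP(X>y)^{1-1/p}.
\]
Letting $y\to\infty$, then $p\to\infty$ and $\eta\to0$, we obtain \eqref{E:Tail2}.
\end{proof}

\section{Proof of Theorem \ref{T:Bose}}\label{Sec:Bose}

\begin{proof}[Proof of Theorem \ref{T:Bose}]
In the setting of Section \ref{Sub:2d}, the Fourier transform identifies $L^2(\R^2)$ with $L^2(\fm)$, and \eqref{E:Phi} is the Dyson series of $e^{-t\cH_N^\ep}$. For $h\in L^2(\R^2)$, put $\mathcal M_\ep^h(t)=\langle h^{\otimes N},e^{-t\cH_N^\ep}h^{\otimes N}\rangle$. Then $\mathcal M_\ep^h(t)=\EE\,\cZ(t)^N$ for $h=Y(1,\cdot)$. By scaling, $\cB_N/\gamma$ does not depend on $\gamma$.

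For the upper bound, take $\gamma=1$ and $z=e^{(A_N+1)/\Theta}$. Let $\hat h$ be bounded with compact support. Then $|\hat h|\le C_h\hat Y(1,\cdot)$. All kernels in \eqref{E:Phi} are nonnegative, so $\mathcal M_\ep^h(t)\le C_h^{2N}\EE\,\cZ(t)^N$. By Lemma \ref{L:Up} and Fatou's lemma,
\[
\int_0^\infty e^{-zt}\langle h^{\otimes N},e^{-t\cH_N}h^{\otimes N}\rangle\,\ud t<\infty .
\]
Hence the spectral measure of $h^{\otimes N}$ is carried by $[-z,\infty)$. These vectors span a dense subspace of the symmetric functions. Thus $\cB_N\le z$, which gives
\[
\log(\cB_N/\cB_2)\le c_*N+CN^{9/10}.
\]

For the lower bound, take $\gamma=\gamma_N$ and $h=Y(1,\cdot)$. The function $\mathcal M_\ep^h$ is nonnegative and convex, so it is at most $\mathcal M_\ep^h(0)+\mathcal M_\ep^h(T)$ on $[0,T]$. Lemma \ref{L:Low} gives
\[
e^{\eta T/4}\le\|h\|_{L^2}^{2N}\big(1+e^{T\cB_N}\big)\qquad\text{for all }T\ge N^2 .
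\]
Letting $T\to\infty$, we get $\cB_N\ge\eta/4$. Since $\cB_2=\gamma_N$, this means
\[
\cB_N/\cB_2\ge\frac\eta4\,e^{(1-4\eta)c_*N}
\]
for large $N$. As $\eta$ is arbitrary, the theorem follows from Remark \ref{R:Const}.
\end{proof}

\appendix
\section{Mittag-Leffler function}\label{Sec:App}

\subsection{Some standard properties}

Recall that $E_{\beta,\beta}(x)=\sum_{n\ge0}x^n/\Gamma(\beta n+\beta)$. Let $0<\beta\le1$. The following three facts are classical; see \cite{GKMR,Sch}.

\begin{enumerate}
\item[(1)] For $a\ge0$, the function $t^{\beta-1}E_{\beta,\beta}(-at^\beta)$ has the Laplace transform $1/(z^\beta+a)$. For $\beta<1$ it equals
\[
\int_0^\infty e^{-t\omega}\,\frac1\pi\,\frac{\omega^\beta\sin\pi\beta}{\omega^{2\beta}+2a\omega^\beta\cos\pi\beta+a^2}\,\ud\omega .
\]
With $a=a(k)$, this defines the measure $\sigma_k$ in \eqref{E:Spec}.

\item[(2)] The function $x\mapsto E_{\beta,\beta}(-x)$ is completely monotone on $[0,\infty)$. It is therefore positive, decreasing and log-convex, and its logarithmic derivative is smallest at zero. Hence
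\begin{equation}\label{E:LogConv}
E_{\beta,\beta}(-x)\le e^{Cb}E_{\beta,\beta}(-x')\qquad\text{if }x,x',b\ge0\text{ and }x'\le x+b .
\end{equation}

\item[(3)] One has $E_{\beta,\beta}(-x)\le C(1+x)^{-2}$ for $x\ge0$.
\end{enumerate}

Since $d<2\alpha$, fact (3) shows that $\hat Y(1,\cdot)$ is integrable. So $Y(1,\cdot)$ is bounded and continuous, and $Y(1,0)>0$. The decay $Y(1,x)=O(|x|^{-d-\alpha})$ follows from \cite[Theorem 3.1 and Lemma 7.1]{CHHH}. The scaling in \eqref{E:Y} follows from \eqref{E:FY} and \eqref{E:Crit}.

\subsection{The constants in Remark \ref{R:Const}}

Take $\alpha=\nu=2$, so that $a(k)=|k|^2$.

For $d=2$ and $\beta=1$, we have $\Theta=\int e^{-2|k|^2}\db k=1/(8\pi)$. Weinstein's inequality \cite{Wei} states that $\|v\|_{L^4}^4\le2\|Q\|_{L^2}^{-2}\|\nabla v\|_{L^2}^2\|v\|_{L^2}^2$, with equality for the dilations of $Q$. Hence $L=1/(2\|Q\|_{L^2}^2)$ and $c_*=8\pi/\|Q\|_{L^2}^2$.

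For $d=1$ and $\beta=2/3$, the sharp inequality is $\|v\|_{L^4}^4\le3^{-1/2}\|v'\|_{L^2}\|v\|_{L^2}^3$, with equality for the dilations of $\operatorname{sech}x$; see \cite{Nagy}. Since $\max xy^3/(x^2+y^2)^2=3\sqrt3/16$, we get $L=3/16$. By the substitution $k=t^{1/3}$, fact (1) and Plancherel's identity in time,
\[
\Theta=\frac1{3\pi}\int_0^\infty\hat Y(t,1)^2\,\ud t=\frac1{3\pi^2}\int_0^\infty\frac{\ud\omega}{\omega^{4/3}+\omega^{2/3}+1}=\frac1{\pi^2}\int_0^\infty\frac{x^2\,\ud x}{x^4+x^2+1}=\frac1{2\sqrt3\,\pi}.
\]
Hence $c_*=3\sqrt3\,\pi/4$.

\end{document}
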